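\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\dl}{\underline d}
\newcommand{\s}{\mathfrak s}
\newcommand{\ts}{\mathfrak t}
\newcommand{\CD}{\mathcal C_\Delta}
\newcommand{\HF}{\mathit{HF}^-}
\newcommand{\CF}{\mathit{CF}^-}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\spc}{\operatorname{spin}^c}

\title{Knots of order two with trivial Alexander polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the subgroup of the smooth concordance group formed by knots with Alexander polynomial one contains $(\Z/2)^\infty$. The examples are strongly negative amphichiral. We detect them by applying the invariant $h_{\iota\circ\tau}$ of Dai, Hedden, and Mallick to their double branched covers. It follows that the homology bordism group of involutions also contains $(\Z/2)^\infty$. The main tool is a sharpness theorem: the inequality associated to an equivariant negative-definite $2$-handle becomes an equality once enough trefoils are tied into the attaching circle.
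\end{abstract}

\maketitle

\section{Introduction}

Let $K\subset S^3$ be a knot with Alexander polynomial one. Freedman's theorem says that $K$ is topologically slice \cite{FQ}. Such knots form a subgroup $\CD$ of the smooth concordance group $\mathcal C$, and its free part has been much studied. Endo found a $\Z^\infty$-subgroup \cite{Endo}, and Kim and Park found a $\Z^\infty$-summand \cite{KP}.

The natural candidates for torsion are the negative amphichiral knots, since they satisfy $2[K]=0$. Hedden, Kim, and Livingston used these to construct a $(\Z/2)^\infty$-subgroup of topologically slice knots \cite{HKL}. However, they also proved that their subgroup meets $\CD$ trivially. Boyle and Chen later found non-slice amphichiral knots of determinant one, using the Alexander polynomial as the obstruction \cite{BC}. As far as we know, it has remained open whether $\CD$ has any torsion. Our main result settles this.

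\begin{theorem}\label{thm:main}
The group $\CD$ contains a subgroup isomorphic to $(\Z/2)^\infty$, generated by strongly negative amphichiral knots with Alexander polynomial one.
\end{theorem}

\noindent
Here $K$ is \emph{strongly negative amphichiral} if some orientation-reversing involution of $S^3$ preserves $K$ and reverses its orientation.

Most sliceness obstructions vanish on such knots. There is no topological obstruction, and every homomorphism from $\mathcal C$ to a torsion-free group vanishes. The cyclic branched covers are amphichiral integer homology spheres, so their $d$-invariants are zero. Moreover, the knots are smoothly slice in a rational homology ball, by a theorem of Kawauchi \cite{Kaw}.

We use an invariant that Dai, Hedden, and Mallick introduced to detect corks \cite{DHM}; see also the work of Alfieri, Kang, and Stipsicz \cite{AKS}. Let $\tau$ be the covering involution on $\Sigma_2(K)$, and let $\iota$ be the conjugation symmetry of Hendricks and Manolescu \cite{HM}. The local equivalence class $h_{\iota\circ\tau}$ of $(\CF(\Sigma_2(K)),\iota\circ\tau)$ is an additive concordance invariant. Write $\dl$ for its lower correction term.

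\begin{theorem}\label{thm:d}
For every $T>0$, there is a strongly negative amphichiral knot $K$ with $\Delta_K=1$ and $\dl(\Sigma_2(K))\le -T$.
\end{theorem}

The group in which $h_{\iota\circ\tau}$ takes values is known to contain $2$-torsion. The difficulty has been to realize such classes by manifolds; see \cite{Hom}, and see \cite{HSZ} for a vanishing theorem for symmetric splices. Theorem~\ref{thm:d} gives a realization in the equivariant setting. Let $\Theta^\tau_\Z$ be the homology bordism group of involutions of \cite{DHM}, whose kernel over $\Theta^3_\Z$ was shown there to contain $\Z^\infty$.

\begin{corollary}\label{cor:theta}
The group $\Theta^\tau_\Z$ contains a subgroup isomorphic to $(\Z/2)^\infty$, generated by double branched covers of knots with Alexander polynomial one.
\end{corollary}

Our main tool complements the monotonicity theorem of \cite{DHM}. It does not involve amphichirality.

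\begin{theorem}\label{thm:sharp}
Let $L\cup K$ be a framed link in $S^3$, each of whose components is strongly inverted by one rotation $\tau$. Suppose that surgery on $L$ gives a rational homology sphere $Y$, and that the $2$-handle along $K$ is negative definite. Add $2n$ right-handed trefoil summands to $K$, placed symmetrically, and let $W_n:Y\to Y_n$ be the resulting $2$-handle cobordism. If $n$ is sufficiently large, then for every $\spc$-structure $\s$ on $Y_n$,
\[
\dl(Y_n,\s)=\max_{\ts|_{Y_n}=\s}\Big(\dl(Y,\ts|_Y)+\frac{c_1(\ts)^2+1}{4}\Big),
\]
where $\ts$ ranges over $\spc$-structures on $W_n$.
\end{theorem}

\subsection{The construction}
We obtain $K$ by tying knots into the bands of a symmetric diagram of the unknot. This forces $\Delta_K=1$. Tying knots into bands is a classical device, and it is also the starting point of \cite{HKL}. In the double cover, the bands become $2$-handles, which occur in mirror pairs. We attach the negative-definite handles first. Theorem~\ref{thm:sharp} then bounds $\dl(\Sigma_2(K))$ by a maximum, over a set of $\spc$-structures, of terms involving a simpler manifold $Z\#{-Z}$.

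Any additive invariant of $Z\#{-Z}$ must be nonnegative somewhere on this set, and it is essential that $\dl$ is not additive. There are classes $C$ for which both $\dl(C)$ and $\dl(-C)$ are very negative. We build these from the sums of torus knots studied by Dai, Mallick, and Stoffregen \cite{DMS}. The amphichiral symmetry lifts to a map of order four on the cover. This allows us to choose the set of $\spc$-structures so that the contributions of $Z$ and $-Z$ never cancel.

The construction uses lattices of large rank, and it does not produce a small explicit knot. We do not know whether the subgroup of Theorem~\ref{thm:main} is a summand.

\subsection{Organization}
Section~\ref{sec:links} describes the surgery diagrams that we use. Section~\ref{sec:floer} reviews the Floer theory and carries out one computation. In Section~\ref{sec:cob} we prove Theorem~\ref{thm:sharp} and adapt it to amphichiral cobordisms. Section~\ref{sec:lattice} contains two lemmas on lattices. The remaining results are proved in Section~\ref{sec:results}. All Floer homology has coefficients in $\Z/2$.

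\section{Strong links and branched covers}\label{sec:links}

Define $\theta:S^3\to S^3$ by $\theta(x,y,z)=(-y,x,-z)$. This map reverses orientation, and $\tau=\theta^2$ is rotation about the $z$-axis. The quotient $S^3/\tau$ is a $3$-sphere, in which the axis becomes an unknot $O$. The map $\theta$ descends to an orientation-reversing involution $\sigma$. Its two fixed points are the images of $0$ and $\infty$, and they lie on $O$.

\begin{definition}
A \emph{strong link} is an oriented, evenly framed link in $S^3\setminus\{0,\infty\}$, each component of which is $\tau$-invariant and meets the axis twice. It is \emph{symmetric} if it has the form $L\cup\theta L$ with $L\cap\theta L=\emptyset$. Here $\theta L$ carries the negatives of the framings of $L$.
\end{definition}

Write $X(L)$ for the trace of a strong link $L$, and $Y(L)$ for its boundary. The involution $\tau$ extends over $X(L)$ and acts by $-1$ on $H_2$; see \cite[Section 5.1]{DHM}. Each component of $L$ projects to an arc with endpoints on $O$. By the Montesinos trick \cite{Mon}, $Y(L)$ is the double cover of $S^3$ branched over a link $k(L)$, obtained from $O$ by band surgery along these arcs. Since the framings are even, all bands are compatible with an orientation of $O$.

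For a component $K$, let $K^*$ denote a small $0$-framed $\tau$-invariant meridian of $K$, centered at a point where $K$ meets the axis.

\begin{lemma}\label{lem:moves}
The following moves preserve the isotopy class of $k(L)$.
\begin{enumerate}
\item Adding any new component $K$, together with $K^*$.
\item A \emph{double slide} of $L_i$ over $L_j$, which replaces the class $[L_i]$ by $[L_i]\pm2[L_j]$.
\end{enumerate}
In a symmetric link, either move can be made simultaneously with its image under $\theta$.
\end{lemma}

\begin{proof}
The band of $K^*$ splits off a small unknot containing one foot of the band of $K$. The band of $K$ joins this unknot back on, and it can then be retracted. This proves (1).

For (2), choose a framed push-off $\lambda$ of $L_j$ disjoint from $\tau\lambda$. Slide $L_i$ over $\lambda$ along a band $\beta$, and over $\tau\lambda$ along $\tau\beta$. Since $\tau$ reverses both $L_i$ and $L_j$, the two slides have the same sign. Together they form an equivariant isotopy of $L_i$ in the surgery on the other components, so the branch set is unchanged. General position gives the last assertion.
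\end{proof}

To \emph{tie} a knot $J$ into a component $K$ is to replace $K$ by $J\#K\#J^r$, where $\tau$ exchanges the two new summands. The framing is kept the same. Downstairs, this ties $J$ into the corresponding band. A \emph{symmetric tie} also ties the mirror of $J$ into $\theta K$. Ties preserve the linking matrix. We use this to identify homology groups and $\spc$-structures before and after a tie.

\begin{lemma}\label{lem:alex}
Let $L$ be a symmetric strong link such that $k(L)$ is the unknot. If $L'$ is obtained from $L$ by symmetric ties, then $k(L')$ is a strongly negative amphichiral knot with Alexander polynomial one.
\end{lemma}

\begin{proof}
The bands are invariant under $\sigma$. Hence $\sigma$ preserves $k(L')$, and it reverses this knot because it has fixed points on it. Tying $J$ into a band is a satellite operation along a small circle around the band. These circles form an unlink. Each has linking number zero with the knot, since the bands respect orientation. A satellite operation of winding number zero preserves the Alexander polynomial.
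\end{proof}

\section{Floer-theoretic overview}\label{sec:floer}

\subsection{The invariant}
Let $Y$ be a rational homology sphere with an orientation-preserving involution $\tau$ that has fixed points. Let $\s$ be a $\spc$-structure with $\tau_*\s=\bar\s$. Then $\rho=\iota\circ\tau$ is a homotopy involution of $\CF(Y,\s)$. Write
\[
[Y,\s]=h_{\iota\circ\tau}(Y,\s)
\]
for the local equivalence class of $(\CF(Y,\s)[-2],\rho)$. It lies in the group $\mathfrak I_\Q$ of rationally graded $\iota$-complexes \cite{HMZ}. The number $\dl(Y,\s)-2$ is the greatest degree of a $\rho$-invariant, $U$-nontorsion element of $\HF(Y,\s)$. Omitting the invariance condition gives the usual correction term $d$.

We use two facts.
\begin{enumerate}
\item[(A)] The class $[Y,\s]$ is additive under equivariant connected sum and changes sign under orientation reversal. It is unchanged by conjugating $\s$.
\item[(B)] If $\tau$ extends over a cobordism $W:Y\to Y'$ with $b_1(W)=0$, and $\tau_*\ts=\bar\ts$, then $F_{W,\ts}$ commutes with $\rho$. If $W$ is also negative definite, then $F_{W,\ts}$ preserves the property of being nontorsion, and so
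\begin{equation}\label{eq:mono}
\dl(Y',\ts|_{Y'})\ \ge\ \dl(Y,\ts|_Y)+\frac{c_1(\ts)^2+b_2(W)}4 .
\end{equation}
\end{enumerate}
See \cite[Sections 4 and 6]{DHM} and \cite[Theorem 1.1]{HMZ}. These references state the results for integer homology spheres or for self-conjugate structures. Their proofs consist of naturality statements for cobordism maps, which hold for each $\spc$-structure. Independence of basepoints and paths uses only $b_1=0$. The proofs therefore apply in the present setting.

Since $\tau$ acts by $-1$ on $H^2(X(L))$, it conjugates every $\spc$-structure on $X(L)$. Thus (A) and (B) apply to all $\spc$-structures on the manifolds and cobordisms arising from strong links. Applied to double branched covers with their spin structures, they also show that $K\mapsto[\Sigma_2(K)]$ is a homomorphism $\mathcal C\to\mathfrak I_\Q$.

Both $d$ and $\dl$ are functions on $\mathfrak I_\Q$. The first is a homomorphism, the second is superadditive, and $\dl\le d$. Set $\|C\|=\max(|\dl(C)|,|\dl(-C)|)$. It follows that
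\begin{equation}\label{eq:norm}
|d(C)|\le\|C\|\qquad\text{and}\qquad \dl(C+C')\le\dl(C)+\|C'\|.
\end{equation}
If $\HF(Y,\s)$ is a single tower, then adding $[Y,\s]$ simply shifts $d$ and $\dl$ by $d(Y,\s)$.

\subsection{The mapping cone}\label{sec:cone}
Let $W:Y\to Y'$ be a $2$-handle cobordism along a knot $K$ in a rational homology sphere, with rational framing $\lambda<0$. The surgery formula of Ozsv\'ath and Szab\'o \cite[Theorem 6.1]{OS} identifies $\CF(Y',\s)$ with the cone of a map
\[
\bigoplus_\ts A_\ts\longrightarrow\bigoplus_\ts B_\ts .
\]
The index $\ts$ runs over the $\spc$-structures on $W$ that restrict to $\s$. We need only the following properties.
\begin{enumerate}
\item $B_\ts$ is $\CF(Y,\ts|_Y)$, with degrees raised by $(c_1(\ts)^2+1)/4$. Its inclusion into the cone induces $F_{W,\ts}$.
\item For some $s=s(\ts)\in\Q$, the complex $A_\ts$ is the subcomplex $\{i<0,\ j<s\}$ of $\mathit{CFK}^\infty(Y,K,\ts|_Y)$. Its degrees are raised by $(2s-\lambda)^2/4\lambda+5/4$.
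\end{enumerate}
For the minus version and the absolute gradings, see \cite[Section 1.1]{HL}. For the statement about cobordism maps, see also \cite[Section 5]{MT} and \cite[Section 14]{MO}.

\subsection{A basic example}
For even $n\ne0$, label the $\spc$-structures on $S^3_n(K)$ by $t\in\Z/n$. The label $t$ means that the structure extends over the trace with $c_1$ evaluating to $2t$ on a generator. For the unknot $O$ and $|t|\le|n|/2$,
\begin{equation}\label{eq:lens}
d(S^3_n(O),t)=\frac{t^2}{n}-\frac{\operatorname{sign}(n)}4 .
\end{equation}
Now let $n\ge2g(K)$ be positive. For $|s|\le n/2$, the label $n/2+s$ corresponds to the large surgery complex $A_s^-$. Its homology is a single tower when $|s|\ge g(K)$.

The next lemma is a variant of computations in \cite{DMS}.

\begin{lemma}\label{lem:gap}
Let $p$ be even and $J=T_{p,p+1}$. Give $J\#J^r$ the strong inversion that exchanges the summands. If $n\ge 2p(p-1)$ is even and $Z=S^3_n(J\#J^r)$, then
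\[
\dl(Z,n/2)\le d(Z,n/2)-p+2 .
\]
\end{lemma}

\begin{proof}
By the equivariant large surgery formula \cite{HM,Mal}, we may compute in $A_0^-$ using the actions of $\iota$ and $\tau$ on the knot complex.

The complex of $J$ is a staircase with even generators $x_0,\dots,x_{p-1}$, and one odd generator between each consecutive pair. Put $a_l=l(l+1)/2$. Assign to $x_l$ the pair $(a_l,a_{p-1-l})$. Assign to each odd generator the coordinatewise maximum of the pairs of its two neighbors. The complex of $J^r$ has generators $x_l^r$, with the two coordinates exchanged.

Pairs add under tensor product. Up to an overall shift, a product generator with pair $(a,b)$ and with $e$ odd factors gives a generator of $A_0^-$ in degree $e-2\max(a,b)$. The generator $x_l\otimes x_l^r$ has
\[
a=b=a_l+a_{p-1-l}\ge p^2/4,
\]
with equality for $l=p/2$. If $l\ne l'$, convexity shows that $x_l\otimes x^r_{l'}$ has
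\[
\max(a,b)\ge2a_{p/2}=p^2/4+p/2 .
\]
The same bound holds for each generator with an odd factor, since its pair dominates one of these. So the top degree is $-p^2/2$. In degrees above $-p^2/2-p+2$, the homology has a basis of $U$-multiples of the $x_l\otimes x_l^r$. A homogeneous sum of these is nontorsion exactly when it has an odd number of terms.

By \cite[Theorem 4.3]{DMS}, $\tau$ acts by $x\otimes y^r\mapsto y\otimes x^r$, and $\iota$ acts by the tensor product of the two staircase reflections. Both formulas hold up to terms involving the basepoint maps $\Phi$ and $\Psi$. Those terms vanish on even generators. Therefore
\[
\rho(x_l\otimes x_l^r)=x_{p-1-l}\otimes x_{p-1-l}^r .
\]
This permutation has no fixed points, because $p$ is even. Every invariant class in the given range of degrees is thus torsion.
\end{proof}

\section{Equivariant cobordisms}\label{sec:cob}

\subsection{Sharpness}

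\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
The right-hand side is finite and independent of $n$. By \eqref{eq:mono}, it is a lower bound for $\dl(Y_n,\s)$. There are only finitely many $\s$, so we may fix $j_0$ such that $j_0+2$ is less than all of these lower bounds.

We claim that for large $n$, every $A_\ts$ vanishes in degrees at least $j_0$. In the complex of the right-handed trefoil, an element at filtration level $(i,j)$ has degree $i+j-1$, and this is at most $2i$. In $\mathit{CFK}^\infty(Y,K)$, the degree of a generator is within a fixed constant of both $i+j$ and $2i$. By the K\"unneth formula, there is a constant $c$, independent of $n$, such that a generator for the new attaching circle has degree at most
\[
c+\min(2i,\ i+j-2n).
\]
All degrees in $A_\ts$ are therefore at most
\[
c+\min(0,\ s-2n)+\frac{(2s-\lambda)^2}{4\lambda}+\frac54 .
\]
Recall that $\lambda<0$. Considering $s\le n$ and $s>n$ separately, we see that this tends to $-\infty$ uniformly in $s$. The claim follows.

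By Section~\ref{sec:cone}, the map
\[
\sum_\ts F_{W_n,\ts}:\bigoplus_\ts\HF(Y,\ts|_Y)\longrightarrow\HF(Y_n,\s)
\]
is then an isomorphism in degrees at least $j_0$. By (B), it commutes with $\rho$, which preserves each summand on the left. An invariant nontorsion class in these degrees is therefore a sum $\sum F_{W_n,\ts}(x_\ts)$ in which every $x_\ts$ is invariant. At least one $x_\ts$ is nontorsion. This gives the reverse inequality.
\end{proof}

\subsection{Mirror pairs of handles}
Let $L$ and $L'=L\cup P\cup\theta P$ be symmetric strong links. Suppose that $Y=Y(L)$ and $Y'=Y(L')$ are rational homology spheres, and let $W:Y\to Y'$ be the handle cobordism. The cores of the handles along $P$ span a subgroup $\langle P\rangle$ of $H_2(W,\partial W)\cong H^2(W)$.

\begin{proposition}\label{prop:round}
Suppose that the handles along $P$, attached to $Y$, form a negative-definite cobordism. Then one can make symmetric ties in $P\cup\theta P$ so that every $\spc$-structure $\ts$ on $W$ satisfies
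\[
\dl(Y',\ts|_{Y'})\ \le\ \max_{w\in\langle P\rangle}\Big(\dl\big(Y,(\ts+w)|_Y\big)+\frac{c_1(\ts+w)^2}4\Big).
\]
\end{proposition}

\begin{proof}
Let $P$ have $r$ components. Write $W=W_1\cup_{Y_1}W_2$, where $W_1$ consists of the handles along $P$. The map $\theta$ reverses the intersection form of $W$, so $W$ has signature zero. Hence $W_2$ is positive definite of rank $r$.

Apply Theorem~\ref{thm:sharp} to the components of $P$, one at a time. At each step, tie in as many trefoils as are needed for the manifold already constructed. The structures on $W_1$ that agree with $\ts$ on $Y_1$ are the restrictions of the $\ts+w$. We obtain
\[
\dl(Y_1,\ts|_{Y_1})=\max_{w\in\langle P\rangle}\Big(\dl\big(Y,(\ts+w)|_Y\big)+\frac{c_1((\ts+w)|_{W_1})^2+r}4\Big).
\]
Now tie the mirror knots into $\theta P$. This does not affect $Y_1$. Turning $W_2$ around and applying \eqref{eq:mono} gives
\[
\dl(Y',\ts|_{Y'})\le\dl(Y_1,\ts|_{Y_1})+\frac{c_1(\ts|_{W_2})^2-r}4 .
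\]
Since $\ts+w$ and $\ts$ agree on $W_2$, the two formulas combine to give the proposition.
\end{proof}

\section{Lattices}\label{sec:lattice}

For an even nondegenerate lattice $N$, the \emph{discriminant form} is $v\mapsto v^2\bmod 2$ on $N^*/N$. We write $H$ for the hyperbolic plane, and take $E_8$ to be positive definite. We use three standard results.
\begin{enumerate}
\item Every nondegenerate finite quadratic form is the discriminant form of an even negative-definite lattice. The form determines the signature of any even lattice realizing it, modulo $8$ \cite[Section 1.10]{Nik}.
\item An even lattice with a summand $H$ is determined by its signature pair and its discriminant form. Every automorphism of that form is induced by an isometry \cite[Sections 1.13 and 1.14]{Nik}.
\item There are odd positive-definite unimodular lattices of arbitrarily large minimum. This is the Conway--Thompson theorem \cite[II.9.5]{MH}. Each lies in the genus of the standard lattice of its rank.
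\end{enumerate}

\begin{lemma}\label{lem:long}
Let $q$ be a nondegenerate finite quadratic form, and let $\mu>0$. There is an even negative-definite lattice $N$ with discriminant form $q$ such that $v^2<-\mu$ for all $v\in N^*\setminus N$. The rank of $N$ may be taken arbitrarily large.
\end{lemma}

\begin{proof}
Choose even negative-definite lattices $N_0$ and $N_1$ with discriminant forms $q$ and $-q$. Let $\Gamma$ be a lattice as in (3), of rank $r$. Then $N_0\otimes\Gamma$ is in the genus of $N_0^{\oplus r}$, so its discriminant form is $q^{\oplus r}$. Glue it to $N_1^{\oplus(r-1)}$ along $r-1$ of these summands. The result is an even lattice $N$ with discriminant form $q$.

Every $v\in N^*\setminus N$ has nonzero component in $N_0^*\otimes\Gamma$. In a fixed basis, the form on $N_0^*$ is at most $-c$ times the standard form, for some $c>0$. Hence $v^2\le-c\min(\Gamma)$. This is less than $-\mu$ for a suitable $\Gamma$. To increase the rank, add copies of $-E_8$.
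\end{proof}

Double slides do not change a basis modulo two. We therefore need the following refinement of (2).

\begin{lemma}\label{lem:split}
Let $Q$ be an even nondegenerate lattice. Let $N$ be an even negative-definite lattice of sufficiently large rank, with a given isomorphism between their discriminant forms. Then there are integers $m\ge4k$ and an orthogonal decomposition
\[
Q\oplus H^{m}=N\oplus D,\qquad D\cong E_8^{k},
\]
which induces the given isomorphism. Moreover, $D$ is congruent modulo two to the sum of the first $4k$ copies of $H$.
\end{lemma}

\begin{proof}
Put $m=\operatorname{rk}N-b^-(Q)$ and $\Lambda=Q\oplus H^m$. By (1), $b^+(\Lambda)=8k$ for some $k$. We have $m\ge4k>0$ when $\operatorname{rk}N$ is large. The decomposition now follows from (2).

It remains to arrange the congruence. For the quadratic form $x^2/2\bmod2$, the space $D/2D$ is an orthogonal sum of $4k$ hyperbolic planes. Let $(a,b)$ be a hyperbolic basis of one of them. Write $\Lambda=\langle e,f\rangle\oplus\Lambda'$, where $(e,f)$ is the standard basis of a copy of $H$. For $w\in\Lambda'$, the map
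\[
t_{e,w}(x)=x+(x\cdot e)w-(x\cdot w)e-\tfrac12w^2(x\cdot e)e
\]
is an isometry acting trivially on $\Lambda^*/\Lambda$. The same holds for $t_{f,w}$, and for the exchange of $e$ and $f$.

We now work modulo two. If $a\cdot e=a\cdot f=0$, choose $w\in\Lambda'$ with $a\cdot w=1$. Then $t_{e,w}(a)=a+e$. After this step and a possible exchange, we may assume that $a\cdot f=1$. Since $a$ is isotropic, it equals $t_{f,w}(e)$ for some $w$. So we may assume that $a=e$. Then $b=t_{e,w'}(f)$ for some $w'$, and $t_{e,w'}$ fixes $e$. Thus we can move $(a,b)$ to $(e,f)$. The other planes then lie in $\Lambda'/2\Lambda'$, and we continue by induction.
\end{proof}

\section{Results and computations}\label{sec:results}

Throughout this section, let $E=(\Z/6)^2$ and
\[
\mathcal G=\{(x,x')\in E\oplus E:\ x_1'=4x_1+1,\ \ x_2'=2x_2+1\}.
\]
For $(x,x')\in\mathcal G$, the coordinate $x_1'$ is odd. Modulo three we have $x_1'\equiv x_1+1$ and $x_2'\equiv-x_2+1$. In particular,
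\begin{equation}\label{eq:distinct}
x'\not\equiv\pm x\pmod 3 .
\end{equation}

\subsection{Connected sums}

\begin{proposition}\label{prop:sum}
Let $T>0$. There is a strong link $C=c_1\cup\dots\cup c_9$, obtained by tying knots into a split union of unknots with framings $n_i\neq0$, and there is a homomorphism $\phi:E\to\bigoplus_i\Z/n_i$, with the following properties.
\begin{enumerate}
\item $\sum_i\phi_i(x)^2/n_i\in2\Z$ for all $x\in E$.
\item $\dl\big([Y(C),\phi(x)]-[Y(C),\phi(x')]\big)\le-T$ for all $(x,x')\in\mathcal G$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\epsilon(x)=x_1\bmod2$. Let $\chi_1,\dots,\chi_4$ be the reductions modulo three of $x_1$, $x_2$, $x_1+x_2$, and $x_1-x_2$. The set $\{j:\chi_j(x)=0\}$ determines $x$ modulo three, up to sign.

All framings will be multiples of $72$. For $1\le j\le4$, we tie $T_{p_j,p_j+1}$ into $c_j$, where $p_j$ is even and $n_j\ge3p_j(p_j-1)$. The other components are left unknotted. Define
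\[
\phi_j=n_j\Big(\frac\epsilon2+\frac{\chi_j}3\Big),\qquad
\phi_{4+j}=\frac{n_{4+j}\chi_j}3,\qquad
\phi_9=\frac{n_9\epsilon}2 .
\]
Each $\phi_i(x)$ is a multiple of $n_i/6$, so (1) holds.

Write $Z_i$ for the surgery on $c_i$. For $1\le j\le4$, set
\[
C_j=[Z_j,n_j/2]+[Z_{4+j},0]-[Z_j,n_j/2+n_j/3]-[Z_{4+j},n_{4+j}/3].
\]
The last three terms are represented by single towers. Hence Lemma~\ref{lem:gap} gives
\[
\dl(C_j)\le d(C_j)-p_j+2 .
\]
By \eqref{eq:lens}, the dependence of $d(C_j)$ on $n_{4+j}$ is through the term $-n_{4+j}/9$. We can therefore place $d(C_j)$ in any closed interval of length $16$.

Choose the parameters in increasing order of $j$. Put $b_j=\sum_{i<j}\|C_i\|$. Taking $p_j$ large and then choosing $n_{4+j}$, we arrange that
\begin{equation}\label{eq:both}
d(C_j)\ge T+b_j\qquad\text{and}\qquad\dl(C_j)\le-T-b_j .
\end{equation}

Now let $(x,x')\in\mathcal G$, so that $\epsilon(x')=1$. First suppose that $\epsilon(x)=1$. By (A), the class in (2) is
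\[
\sum_{\chi_j(x)=0}C_j-\sum_{\chi_j(x')=0}C_j=\sum_je_jC_j,\qquad e_j\in\{0,\pm1\}.
\]
By \eqref{eq:distinct}, some $e_j$ is nonzero. Take the largest such $j$. If $e_j=1$, then \eqref{eq:norm} and \eqref{eq:both} give
\[
\dl\le\dl(C_j)+b_j\le-T .
\]
If $e_j=-1$, they give
\[
\dl\le d\le-d(C_j)+b_j\le-T .
\]

Finally, suppose that $\epsilon(x)=0$. For $n_9>0$, the ninth summand contributes $-n_9/4$ to the $d$-invariant of the class in (2). The other summands have already been fixed. So (2) holds once $n_9$ is large.
\end{proof}

\subsection{Reducing the homology}
The order of $H_1(Y(C))$ grows with $T$. We now transfer Proposition~\ref{prop:sum} to a manifold whose homology does not depend on $T$.

Let $R=r_1\cup r_2$ be a split strong link of two $(-6)$-framed unknots, lying near the positive $z$-axis. A $\spc$-structure on the trace of $R\cup\theta R$ has
\[
\langle c_1,r_i\rangle=2x_i\qquad\text{and}\qquad\langle c_1,\theta r_i\rangle=2x'_i .
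\]
This labels the $\spc$-structures on $Y(R\cup\theta R)$ by $(x,x')\in E\oplus E$. The labels persist under the moves of Lemma~\ref{lem:moves} and under ties.

\begin{proposition}\label{prop:reduce}
Let $T>0$. By symmetrically adding split cancelling pairs, making double slides, and making ties, one can turn $R\cup\theta R$ into a link $A\cup\theta A$ such that
\[
\dl\big(Y(A\cup\theta A),(x,x')\big)\le-T+3\qquad\text{for all }(x,x')\in\mathcal G .
\]
All ties may be made after the other moves.
\end{proposition}

\begin{proof}
Take $C$ and $\phi$ from Proposition~\ref{prop:sum}. Let $A$ consist of $R$, the nine pairs $c_i\cup c_i^*$, and $m$ cancelling pairs of $0$-framed unknots. The number $m$ will be chosen below. The components of $C$ will take no part in any slide, so their ties can be postponed.

\emph{Step 1: the lattice.}
Let $V$ be the handle cobordism from $Y(C)$ to $Y(A)$. Its intersection lattice is $\Lambda=Q\oplus H^m$, where
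\[
Q=\langle-6\rangle^2\oplus\bigoplus_i\langle-n_i\rangle .
\]
The summand $\langle-n_i\rangle$ is generated by $c_i-n_ic_i^*$. The $\spc$-structures on $V$ have $c_1=2v$ with $v\in\Lambda^*$. The class of $v$ in
\[
\Lambda^*/\Lambda=E\oplus\bigoplus_i\Z/n_i
\]
records the labels of its restrictions to $Y(A)$ and to $Y(C)$. The handles of $V$ form a basis of the sublattice $\mathcal L\subset\Lambda^*$ on which the $E$-component vanishes.

By Proposition~\ref{prop:sum}(1), the graph $\mathcal E=\{(x,\phi(x))\}$ is isometric to the discriminant group of $\langle-6\rangle^2$. In particular it is nondegenerate, so $\Lambda^*/\Lambda=\mathcal E\oplus\mathcal E^\perp$. Let $M=Y(C\cup\theta C)$, which is $Y(C)\#{-Y(C)}$. Choose
\[
\mu>T+\max_\s\dl(M,\s),\qquad\mu>0 .
\]
Apply Lemma~\ref{lem:long} to $\mathcal E^\perp$ to get a lattice $N'$. Put $N=\langle-6\rangle^2\oplus N'$, and identify the discriminant group of the first summand with $\mathcal E$. Lemma~\ref{lem:split} supplies $m$ and a decomposition $\Lambda=N\oplus D$. It has two properties:
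\begin{enumerate}
\item[(i)] each class $(x,\phi(x))$ contains a vector $v_x\in N^*$ with $v_x^2\ge-3$;
\item[(ii)] each $v\in N^*$ whose class is not in $\mathcal E$ has $v^2<-\mu$.
\end{enumerate}

\emph{Step 2: the handles.}
Since $D$ is unimodular, $\mathcal L=\mathcal N\oplus D$, where $\mathcal N=\mathcal L\cap N^*$. Modulo $2\mathcal L$, the summand $D$ is spanned by the $8k$ handles in the first $4k$ copies of $H$. The remaining handles pair evenly with $D$. Their projections to $D$ therefore lie in $2D$, and they span $\mathcal N$ modulo $2\mathcal L$.

It follows that $\mathcal N$ and $D$ have bases whose union is congruent to the handle basis modulo two. Integer matrices of determinant $\pm1$ that are congruent to the identity modulo two are generated by sign changes and by elementary matrices with off-diagonal entry $2$. So this change of basis is achieved by reorienting components and making double slides. After doing so symmetrically, we have
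\[
A=C\cup A_{\mathcal N}\cup A_D,
\]
where the handles along $A_{\mathcal N}$ and $A_D$ are bases of $\mathcal N$ and $D$.

\emph{Step 3: the bound.}
Set $P=A_{\mathcal N}\cup\theta A_D$. These handles are negative definite over $M$, so Proposition~\ref{prop:round} applies. Given $(x,x')\in\mathcal G$, take the structure $\ts$ with
\[
c_1(\ts)=2(v_x+\theta v_{x'}).
\]
It restricts to $(x,x')$ on $Y(A\cup\theta A)$. An element of $\langle P\rangle$ has the form $w+\theta u$, with $w\in\mathcal N$ and $u\in D$. For the resulting structure,
\[
\frac{c_1^2}4=(v_x+w)^2-v_{x'}^2-u^2\le(v_x+w)^2+3 .
\]
Its restriction to $M$ has label $(t,\phi(x'))$, where $(x,t)$ is the class of $v_x+w$.

If $t=\phi(x)$, then Proposition~\ref{prop:sum}(2) bounds the corresponding term of Proposition~\ref{prop:round} by $-T+3$. If $t\neq\phi(x)$, then (ii) and the choice of $\mu$ give the same bound.
\end{proof}

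\subsection{Completing the diagram}

\begin{proof}[Proof of Theorem~\ref{thm:d}]
We first fix a link that does not depend on $T$. Choose strong knots $K_1$ and $K_2$ with
\[
\lk(K_i,r_j)=\delta_{ij},\qquad\lk(K_1,\theta r_1)=4,\qquad\lk(K_2,\theta r_2)=2,
\]
and $\lk(K_i,\theta r_j)=0$ for $i\ne j$. To construct $K_i$, start with an invariant meridian of $r_i$. Then band it to pairs of meridians of $\theta r_i$ that are exchanged by $\tau$.

Let $F=R\cup K_1\cup K_2$. By general position, we may assume that $F\cup\theta F$ is a symmetric strong link. Give $K_1$ and $K_2$ a very negative even framing. Then every principal submatrix of the linking matrix of $F\cup\theta F$ is nonsingular. Moreover, the handles along $K_1\cup K_2$ are negative definite over $Y(R\cup\theta R)$.

Let $F^*=r_1^*\cup r_2^*\cup K_1^*\cup K_2^*$, and set
\[
B=F\cup F^*\cup\theta F\cup\theta F^* .
\]
By Lemma~\ref{lem:moves}(1), $k(B)$ is the unknot.

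Given $T$, apply Proposition~\ref{prop:reduce} to the sublink $R\cup\theta R$ of $B$. Let $Y_1=Y(A\cup\theta A)$. The other components of $B$ form a framed link in $Y_1$. Its homology classes and its rational linking matrix are the same as they were in $Y(R\cup\theta R)$, and so they do not depend on $T$. The constants $\kappa$ and $\kappa'$ below depend only on these data.

Attach the handles along $K_i$ and $\theta K_i$. Apply Proposition~\ref{prop:round} with $P=K_1\cup K_2$, and call the resulting manifold $Y_2$. Adding the core of $K_1$ to a $\spc$-structure changes $(x_1,x_1')$ by $(1,4)$, and adding the core of $\theta K_1$ changes it by $(4,-1)$. Similarly, $K_2$ and $\theta K_2$ change $(x_2,x_2')$ by $(1,2)$ and $(2,-1)$. None of these changes the restriction to $Y_2$.

The two determinants are $-17$ and $-5$, both units modulo six. Hence every $\spc$-structure $\s$ on $Y_2$ extends to a structure $\ts$ on the cobordism with $\ts|_{Y_1}\in\mathcal G$. The cores of $K_1$ and $K_2$ preserve $\mathcal G$. Thus $(\ts+w)|_{Y_1}\in\mathcal G$ for all $w\in\langle P\rangle$. Also, $c_1(\ts+w)^2$ is bounded above, because $P$ is negative definite. Propositions~\ref{prop:round} and \ref{prop:reduce} now give
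\[
\dl(Y_2,\s)\le-T+\kappa\qquad\text{for every }\s .
\]

It remains to attach the four pairs $(K^*,\theta K^*)$, where $K$ runs over the components of $F$. We attach one pair at a time. On homology, attaching $K^*$ has the same effect as deleting $K$. So all intermediate manifolds are rational homology spheres. At each stage, the handles along $K^*$ and $\theta K^*$ therefore have nonzero squares, of opposite signs. Apply Proposition~\ref{prop:round}, taking $P$ to be the negative one. This increases the maximum of $\dl$ over all $\spc$-structures by at most a constant independent of $T$.

We end with a manifold $Y(B')$ satisfying $\dl\le-T+\kappa'$. The link $B'$ is obtained from $B$ by the moves of Lemma~\ref{lem:moves}, made symmetrically, followed by symmetric ties. By Lemma~\ref{lem:alex}, $k(B')$ is a strongly negative amphichiral knot with Alexander polynomial one. Its double branched cover is $Y(B')$. Replacing $T$ by $T+\kappa'$ completes the proof.
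\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:theta}]
Each knot $K$ in Theorem~\ref{thm:d} is isotopic to its concordance inverse. So $2[K]=0$ in $\mathcal C$, and $2[\Sigma_2(K)]=0$ in $\mathfrak I_\Q$. The values of $\dl$ on these classes are unbounded. The classes therefore span an infinite-dimensional vector space over $\Z/2$. Choose knots $K^{(1)},K^{(2)},\dots$ whose classes are linearly independent. Since $K\mapsto[\Sigma_2(K)]$ is a homomorphism, these knots generate a copy of $(\Z/2)^\infty$ in $\CD$.

Each $\Sigma_2(K^{(i)})$ is an integer homology sphere. The map $\theta$ induces an orientation-reversing diffeomorphism of it that commutes with $\tau$. Hence $(\Sigma_2(K^{(i)}),\tau)$ has order at most two in $\Theta^\tau_\Z$. These elements are independent because $h_{\iota\circ\tau}$ is a homomorphism on $\Theta^\tau_\Z$ \cite[Theorem 1.2]{DHM}.
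\end{proof}

\end{document}
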